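\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\p}{\mathfrak p}
\newcommand{\hA}{\widehat A}
\newcommand{\Bcr}{\mathbf B_{\mathrm{cris}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\HP}{HP}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Ordinary primes in families]{An abundance of ordinary primes in families}
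\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14F30, 14D07. Secondary: 11G10, 11G18, 14J32}

\begin{abstract}
Consider a smooth projective family over a number field, with connected algebraic monodromy group $M$. If the endomorphisms of cohomology commuting with $M$ have Hodge type $(0,0)$, we prove that the family is generically ordinary at all but finitely many of the primes that split in an explicit number field. This settles the ordinarity conjecture for the generic fibers of these families. For an arbitrary family, we prove that a subfamily with the same group $M$ has the same generic Newton polygon at all but finitely many primes.

In particular, a Hodge generic curve in $\mathscr A_g$ defined over a number field meets the ordinary locus modulo every large prime. We deduce the ordinarity conjecture for complex abelian varieties which have $\Q$-simple adjoint Mumford--Tate group and are not defined over $\Qbar$, and for very general Calabi--Yau threefolds with $h^{2,1}\ge2$.
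\end{abstract}

\maketitle

\section{Introduction}
Our aim in this paper is to show that monodromy forces ordinary reduction. The \emph{ordinarity conjecture}, which for abelian varieties goes back to Serre, predicts that every smooth projective complex variety has a Zariski dense set of reductions whose Newton and Hodge polygons agree. Such a variety is a geometric generic fiber of a family $f\colon X\to S$ over a number field. It therefore suffices to find infinitely many primes $\p$ for which the reduction of $f$ modulo $\p$ is generically ordinary.

We do this for every \emph{Hodge-rigid} family. By this we mean that the endomorphisms of cohomology which commute with the connected monodromy group $M$ all have type $(0,0)$. The condition holds, for example, if $M$ acts absolutely irreducibly. We prove (Theorem~\ref{thm.ordinary}) that a Hodge-rigid family is generically ordinary at all but finitely many of the primes that split in a number field $K_M$ determined by the Dynkin diagram of $M$. For symplectic monodromy $K_M=\Q$, so only finitely many primes are lost. The base may be a curve, and the family need not have a CM fiber or a degenerate fiber.

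Our second result requires no hypothesis on the Hodge structure. It says (Theorem~\ref{thm.subfamily}) that passing to a subfamily with the same group $M$ changes the generic Newton polygon at only finitely many primes. Hence a subvariety with full monodromy in a Shimura variety of Hodge type is generically $\mu$-ordinary at all but finitely many primes, split or not.

Both proofs rest on one observation. For an irreducible summand of a Gauss--Manin connection, Frobenius modulo $p$ can be normalized so that its kernel is the first proper step of the Hodge filtration. Its values are horizontal sections. A Wronskian identity, found once in characteristic zero, shows that for large $p$ no nonzero horizontal section lies in that step. So Frobenius cannot be nilpotent. Applying this to all exterior powers recovers the whole Newton polygon.

In the last section we treat abelian varieties, Lefschetz pencils, and Calabi--Yau threefolds. Our method needs a parameter with respect to which one can differentiate. It does not prove the conjecture for varieties defined over $\Qbar$.

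\subsection*{Review of Earlier Work}
Ordinarity has been approached through differential equations, through moduli spaces, and through Galois representations. We summarize the results closest to ours.

In 1958, Igusa \cite{Igu58} used the fact that the Hasse invariant of the Legendre family solves the Picard--Fuchs equation to show that its roots are simple. Manin \cite{Man61} and Katz \cite{Kat72} extended this link between Frobenius and the Gauss--Manin connection to curves and then to arbitrary families. The horizontality that we use is theirs. The related idea that Frobenius permutes the irreducible summands of a Gauss--Manin connection appears in the work of Krishnamoorthy--Sheng \cite{KrSh20}.

Koblitz \cite{Kob75} studied generic Hasse--Witt matrices of curves and complete intersections, and in 1990 Illusie \cite{Ill90} proved that generic complete intersections are ordinary. Wedhorn \cite{Wed99} proved the density of the $\mu$-ordinary locus in Shimura varieties of PEL type. This was extended to Hodge type by Wortmann \cite{Wor13} and Kisin--Madapusi Pera--Shin \cite{KMS22}. These theorems concern entire moduli spaces, and they do not prevent a given subfamily from falling into a smaller stratum at infinitely many primes.

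Subfamilies have been studied most closely for abelian covers of the line. Bouw \cite{Bou01} found the generic $p$-rank of these families for large $p$. Lin--Mantovan--Singhal \cite{LMS23} proved generic $\mu$-ordinarity for large $p$ and at most five branch points, and in 2026 Blache \cite{Bla26} removed both restrictions. Their arguments use the explicit form of the covers. They give precise information on the primes, which ours do not.

For an individual variety, the conjecture is known for CM abelian varieties, for elliptic curves, for abelian surfaces by Katz and Ogus \cite{Ogu82}, and for K3 surfaces \cite{BoZa09}. Noot \cite{Noo95} and Pink \cite{Pin98} treated abelian varieties with certain small Mumford--Tate groups. Musta\c{t}\u{a}--Srinivas \cite{MuSr11} showed that a weak form of the conjecture would imply the expected comparison between multiplier ideals and test ideals. To our knowledge, the conjecture was open even for the generic point of an arbitrary Hodge generic curve in $\mathscr A_g$.

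\section{Background material}

\subsection{Background notation}
A \emph{family} is a smooth projective morphism $f\colon X\to S$ with geometrically connected fibers of dimension $m$, where $S$ is a smooth, geometrically connected variety over a number field $E\subset\C$. We spread all objects out over $\mathscr O_E[1/N]$. The letter $\p$ denotes a nonzero prime of this ring, and $p$ its residue characteristic. \emph{Almost all} means all but finitely many. We will enlarge $E$ and $N$ finitely many times, always independently of $\p$.

Fix a degree $n$. Let $\NP_\p(f)$ be the Newton polygon of $H^n_{\mathrm{cris}}$ of the geometric generic fiber of the reduction of $f$ modulo $\p$. Let $\HP(f)$ be the Hodge polygon, in which the slope $j$ has multiplicity $h^{j,n-j}$. The value of either polygon at an integer $k$ is the sum of its $k$ smallest slopes, which is the smallest slope of the $k$-th exterior power. For almost all $\p$, the polygon $\NP_\p(f)$ is unaffected by changing the model, enlarging $E$, or making a dominant base change.

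\begin{df}
The family $f$ is \emph{generically ordinary at $\p$ in degree $n$} if $\NP_\p(f)=\HP(f)$. A fiber is \emph{ordinary} if its Newton and Hodge polygons agree in every degree.
\end{df}

\begin{conj}[Ordinarity conjecture]\label{conj.ord}
Let $Y$ be a smooth projective complex variety, with a smooth projective model over a finitely generated subring $R\subset\C$. The closed points with ordinary fiber are Zariski dense in $\Spec R$.
\end{conj}

\begin{rem}\label{rem.dense}
The conjecture does not depend on the model. Ordinarity is an open condition in characteristic $p$ \cite[\S2.3]{Kat79}. So if $f$ is generically ordinary in all degrees at infinitely many primes, then the conjecture holds for every \emph{generic fiber} of $f$, that is, for the fiber over any point of $S(\C)$ lying over the generic point of $S$.
\end{rem}

\subsection{Monodromy and the Hodge filtration}
Choose $s\in S(\Qbar)$ and put $V=H^n(X_s(\C),\Q)$. The \emph{connected monodromy group} $M\subset GL(V)$ is the identity component of the Zariski closure of the image of $\pi_1(S(\C),s)$. It is semisimple \cite[4.2.9]{Del71}, and it is unchanged by dominant base change.

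\begin{df}
Let $K_M$ be the finite Galois extension of $\Q$ cut out by the action of $\Gal(\Qbar/\Q)$ on the Dynkin diagram of $M_{\Qbar}$.
\end{df}

After enlarging $E$ and replacing $S$ by an \'etale neighborhood of $s$, we may and do assume the following. The Zariski closure of the monodromy is $M$ itself, the point $s$ is $E$-rational, and $S=\Spec A$ has \'etale coordinates $t_1,\dots,t_d$ vanishing at $s$. We also shrink $S$ around $s$ so that each filtered bundle we meet has free graded pieces. Such a bundle has an \emph{adapted basis}: a basis $e_\nu$, with degrees $d_\nu$, such that $\Fil^j$ is spanned by the $e_\nu$ with $d_\nu\ge j$. We write $\nabla_a$ for covariant differentiation along $\partial/\partial t_a$.

We will use Deligne's theorem of the fixed part \cite[4.1.1]{Del71}. If $Y\to S$ is smooth and projective and $\overline Y$ is a smooth compactification of $Y$, it says that the monodromy invariants in $H^*(Y_s,\Q)$ are the image of $H^*(\overline Y,\Q)$. In particular, the $M$-invariant tensors on $V$ form Hodge substructures.

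\begin{df}
The family $f$ is \emph{Hodge-rigid in degree $n$} if $\End_M(V)$ is of type $(0,0)$. It is \emph{Hodge-rigid} if this holds in every degree.
\end{df}

\begin{df}
A \emph{Hodge connection} is a vector bundle $T$ on $S$ with a regular singular integrable connection and a decreasing filtration by subbundles, such that $\Fil^0T=T$ and $T_\C$ underlies a polarizable complex variation of Hodge structure. We write $B(T)$ for its $E$-algebra of horizontal endomorphisms. These need not preserve the filtration.
\end{df}

The basic examples are $H=H^n_{\mathrm{dR}}(X/S)$ and its exterior powers. By the Riemann--Hilbert correspondence, $B(T)\otimes_E\C$ is the endomorphism algebra of the local system of $T$.

\begin{prop}\label{prop.decomp}
After enlarging $E$, a Hodge connection has a decomposition as a filtered connection
\begin{equation}\label{eq.decomp}
T=\bigoplus_{i\in I}L_i\otimes_E U_i .
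\end{equation}
Here the $U_i$ are nonzero graded vector spaces, and the $L_i$ are absolutely irreducible, pairwise non-isomorphic connections with $\Fil^0L_i=L_i\neq\Fil^1L_i$. In particular, $B(T)=\prod_i\End(U_i)$.
\end{prop}
\begin{proof}
Over $\C$ this is \cite[Prop.~1.13]{Del87}. That result gives a decomposition of complex variations of this form, and shows that the variation on an irreducible local system is unique up to shift.

To descend it, let $P\subset B(T)$ be the subalgebra preserving the filtration. Then $P_\C$ is the product of the algebras of filtered endomorphisms of the complex multiplicity spaces. Its primitive idempotents are therefore projectors of rank one. After enlarging $E$, we can write $1\in P$ as a sum of orthogonal idempotents which remain primitive in $P_\C$. They split $T$, as a filtered connection, into absolutely irreducible summands. Two summands whose connections are isomorphic over $\C$ are isomorphic over $E$, and the isomorphism matches their filtrations up to shift. Collecting isomorphic summands and recording the shifts gives \eqref{eq.decomp}.
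\end{proof}

We call the isotypic component $L_i\otimes U_i$ \emph{pure} if $U_i$ is concentrated in one degree, or equivalently if $\End(U_i)$ has type $(0,0)$. Thus $f$ is Hodge-rigid in degree $n$ exactly when every isotypic component of $H$ is pure.

\begin{lm}\label{lm.pure}
If $H_j$ is a pure isotypic component of $H$, then every isotypic component of $\bigwedge^kH_j$ is pure.
\end{lm}
\begin{proof}
Let $h\in\End(V_\C)$ act on $V^{a,n-a}$ by multiplication by $a$. The reductive group $M$ is the stabilizer of its invariant tensors, and $h$ preserves each space of invariant tensors. So $h$ normalizes $\Lie M_\C$. Derivations of a semisimple Lie algebra are inner, so $h=h'+c$ with $h'\in\Lie M_\C$ and $c\in\End_M(V_\C)$.

Let $V_j\subset V_\C$ be the fiber of $H_j$. By purity, $h$ commutes with the matrix algebra $\End_M(V_j)$. So does $h'$, and hence $c$ is a scalar on $V_j$. On $\bigwedge^kV_j$ the Hodge grading is therefore $h'$ plus a scalar. It follows that $\End_M(\bigwedge^kV_j)$ has type $(0,0)$.
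\end{proof}

\subsection{The crystalline Frobenius}
Choose $N$ so that the coordinates, the point $s$, the adapted bases, and the decompositions \eqref{eq.decomp} extend to the model. We also require that the reductions of $S$ be geometrically integral, that the relative Hodge and de Rham cohomology be locally free, and that every $\p\nmid N$ be unramified with $p>2m+1$.

Let $\Lambda$ be the ring of integers of $E_\p$, and let $\hA$ be the $\p$-adic completion of the model of $A$. We write $\widehat T$ for the free $\hA$-module obtained from a bundle $T$. Let $\sigma$ be the Frobenius lift on $\hA$ which extends that of $\Lambda$ and sends $t_a$ to $t_a^p$. Evaluation at $s$ commutes with $\sigma$.

A geometric point $x\colon\hA/p\to\Omega$ has a unique lift $\hA\to W(\Omega)$ commuting with Frobenius \cite[\S2.1]{Kat79}. A $\sigma$-semilinear map $\varphi$ on $\widehat T$ thus induces a semilinear map on $T_x=\widehat T\otimes W(\Omega)$. When this is an $F$-crystal, we write $\lambda(T_x)$ for its smallest slope.

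\begin{thm}[{\cite{BeOg78,Maz73}, \cite[Thm.~6.2]{Fal89}}]\label{thm.mazur}
There is a $\sigma$-semilinear map $\varphi$ on $\widehat H$ such that $H_x=H^n_{\mathrm{cris}}(X_x/W(\Omega))$ for every $x$, and such that the following hold.
\begin{enumerate}
\item[(F1)] $\nabla_a\varphi(w)=p\,t_a^{p-1}\varphi(\nabla_aw)$ for all $w$ and $a$.
\item[(F2)] If $e_\nu$ is an adapted basis, then the elements $p^{-d_\nu}\varphi(e_\nu)$ form a basis over $\hA$.
\end{enumerate}
\end{thm}

Both properties pass to exterior powers. Property (F2) is independent of the adapted basis, since the $p^{-d_\nu}e_\nu$ are a basis of the lattice $\sum_jp^{-j}\Fil^j$.

\begin{thm}[\cite{FoMe87,Fal89}]\label{thm.comparison}
For $Y$ smooth and projective over $\Lambda$ there is an isomorphism
\[
H^*_{\mathrm{dR}}(Y/\Lambda)\otimes_\Lambda\Bcr\cong H^*_{\text{\rm\'et}}(Y_{\overline E_\p},\Q_p)\otimes_{\Q_p}\Bcr .
\]
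It is functorial in $Y$ and compatible with cup products and Frobenius. On the right, Frobenius acts only on $\Bcr$.
\end{thm}

\section{Frobenius structures and their constant parts}
In this section $T$ is a Hodge connection with a fixed decomposition \eqref{eq.decomp}. We show that, for almost all primes, the generic smallest slope of $T$ comes entirely from the multiplicity spaces $U_i$.

\subsection{Horizontal sections modulo $p$}
The reduction of an irreducible connection may have many horizontal sections. The next lemma says that they avoid any subbundle fixed in characteristic zero.

\begin{lm}\label{lm.wronskian}
Let $L$ be a free $A$-module with an irreducible integrable connection, and let $L'\subsetneq L$ be a direct summand. For almost all $\p$, the reduction of $L'$ modulo $\p$ contains no nonzero horizontal section of the reduction of $L$.
\end{lm}
\begin{proof}
Choose a nonzero $\xi\in L^\vee$ vanishing on $L'$. Its iterated derivatives $\nabla^\alpha\xi$ generate a nonzero $\nabla$-stable submodule of $L^\vee$. In characteristic zero such a submodule is a subbundle, so it equals $L^\vee$. Write each member of a basis of $L^\vee$ as an $A$-linear combination of the $\nabla^\alpha\xi$, and enlarge $N$ so that these finitely many identities hold on the model.

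Let $w$ be a horizontal section modulo $\p$ which lies in $L'$. Then $(\nabla^\alpha\xi)(w)=\partial^\alpha(\xi(w))=0$ for every $\alpha$. So a basis of $L^\vee$ kills $w$, and $w=0$.
\end{proof}

\subsection{Frobenius structures}
Put $B_\p=B(T)\otimes_EE_\p$ and $U_{i,\p}=U_i\otimes_EE_\p$.

\begin{df}
A \emph{Frobenius structure} on $T$ at $\p$ is a $\sigma$-semilinear map $\varphi$ on $\widehat T$ which satisfies (F1), (F2), and the following condition.
\begin{enumerate}
\item[(F3)] For every $b\in B_\p$ there is $\theta(b)\in B_\p$ with $\varphi\circ b=\theta(b)\circ\varphi$ on $\widehat T[1/p]$.
\end{enumerate}
\end{df}

By (F2), the map $\varphi$ is injective and its image spans $\widehat T[1/p]$. Hence $\theta$ is unique and is a semilinear automorphism of the algebra $B_\p=\prod_i\End(U_{i,\p})$. It permutes the simple factors, and we denote the resulting permutation of $I$ by $\tau$.

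\begin{prop}\label{prop.factor}
Let $\varphi$ be a Frobenius structure on $T$. There are $\sigma$-semilinear maps
\[
\varphi_i\colon\widehat L_i\to\widehat L_{\tau(i)},\qquad u_i\colon U_{i,\p}\to U_{\tau(i),\p}
\]
such that $\varphi(w\otimes v)=\varphi_i(w)\otimes u_i(v)$. The maps $\varphi_i$ satisfy {\rm(F1)} and {\rm(F2)}. The maps $u_i$ satisfy {\rm(F2)} for the $\Lambda$-lattices given by the model.
\end{prop}
\begin{proof}
By the Skolem--Noether theorem, there is a semilinear bijection $u_i$ such that $\theta(b)=u_ibu_i^{-1}$ on $\End(U_{i,\p})$. Choose a basis $v_1,v_2,\dots$ of $U_i$. Applying (F3) to the projector onto $v_1$ shows that $\varphi(w\otimes v_1)=\varphi_i(w)\otimes u_i(v_1)$ for a unique $\varphi_i(w)\in\widehat L_{\tau(i)}[1/p]$. Applying it to the other matrix units gives the same formula for all $v$. The map $\varphi_i$ inherits (F1) from $\varphi$.

It remains to normalize the factors. Take adapted bases in the targets, and adapted bases rescaled by $p^{-d_\nu}$ in the sources. Let $P$ and $Q$ be the resulting matrices of $\varphi_i$ and $u_i$. By (F2), the Kronecker product $P\otimes Q$ is invertible over $\hA$. Since $Q$ is square, so is $P$. Move a power of $p$ between $\varphi_i$ and $u_i$ so that $Q$ has entries in $\Lambda$, one of which is a unit. Then $P$ has entries in $\hA$. The determinant of $P\otimes Q$ is a product of positive powers of $\det P$ and $\det Q$, so both are units.
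\end{proof}

\begin{df}
The \emph{constant part} of $(T,\varphi)$ is the $F$-isocrystal $U_\p=\bigoplus_iU_{i,\p}$ over the residue field of $\p$, with Frobenius $\bigoplus_iu_i$. We write $\lambda(U_\p)$ for its smallest slope.
\end{df}

\subsection{The smallest slope}

\begin{thm}\label{thm.slope}
Let $g\colon S'\to S$ be a morphism from a smooth, geometrically connected $E$-variety, and suppose that every $g^*L_i$ is irreducible. For almost all $\p$, and for every Frobenius structure on $T$ at $\p$, we have
\[
\lambda(T_x)=\lambda(U_\p),
\]
where $x$ is the image of the geometric generic point of the reduction of $S'$.
\end{thm}
\begin{proof}
We may assume that $S'$ is affine and has \'etale coordinates. Discard the primes at which its reduction is not integral. Discard also those excluded by Lemma~\ref{lm.wronskian} for the subbundles $g^*\Fil^1L_i\subsetneq g^*L_i$. These finitely many primes do not depend on a Frobenius structure.

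Let $R$ be the coordinate ring of $S'$ modulo $\p$, and put $\overline L_i=R\otimes_{\hA}\widehat L_i$. Define $p$-linear maps
\[
\psi_i\colon\overline L_i\to\overline L_{\tau(i)},\qquad \psi_i(c\otimes w)=c^p\otimes\varphi_i(w).
\]
By (F1), every value of $\psi_i$ is horizontal. By (F2),
\[
\psi_i\Bigl(\sum_\nu c_\nu\otimes e_\nu\Bigr)=\sum_{d_\nu=0}c_\nu^p\otimes\varphi_i(e_\nu),
\]
and the vectors $\varphi_i(e_\nu)$ on the right are part of a basis. As $R$ is reduced, the kernel of $\psi_i$ is $\Fil^1\overline L_i$.

Take $w\in\overline L_i$ outside $\Fil^1$. Then $\psi_i(w)$ is nonzero and horizontal. By Lemma~\ref{lm.wronskian}, it again lies outside $\Fil^1$. By induction, no iterate of the maps $\psi$ kills $w$.

Let $\ell$ be the order of $\tau$. Let $\varphi_i^{(\ell)}$ and $u_i^{(\ell)}$ be the $\ell$-fold composites starting at the index $i$. Then $\varphi_i^{(\ell)}$ preserves the lattice $L_{i,x}$. Since $R$ embeds in the field $\Omega$ of $x$, we have just shown that this map is not nilpotent modulo $p$. Its smallest slope is therefore $0$ \cite[\S1.3]{Kat79}. Now $\varphi^\ell$ acts on $L_{i,x}\otimes U_{i,\p}$ as $\varphi_i^{(\ell)}\otimes u_i^{(\ell)}$, and slopes add in a tensor product. So its smallest slope there is that of $u_i^{(\ell)}$. Taking the minimum over $i$ and dividing by $\ell$ proves the theorem.
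\end{proof}

\section{Frobenius structures associated to families}
We now verify (F3) for the crystalline Frobenius and find primes at which $\tau$ is trivial. The two main theorems then follow from Theorem~\ref{thm.slope}.

\subsection{Frobenius and horizontal endomorphisms}

\begin{prop}\label{prop.geometric}
Let $T=\bigwedge^kH$. For almost all $\p$, the crystalline Frobenius is a Frobenius structure on $T$. If in addition $p$ splits completely in $K_M$, then $\tau$ is the identity.
\end{prop}
\begin{proof}
Let $Y$ be the $2k$-fold fiber power of $X$ over $S$, and let $\overline Y$ be a smooth projective compactification over $E$. Enlarge $N$ so that $Y_s\to\overline Y$ extends to a map of smooth projective models. By the K\"unneth formula and Poincar\'e duality, $\End(\bigwedge^kH^n(X_s))$ is a subspace of $H^{2km}(Y_s)$, up to a Tate twist. Consider
\begin{equation}\label{eq.fixed}
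\End\bigl(\textstyle\bigwedge^kH^n(X_s)\bigr)\cap
\operatorname{im}\bigl(H^{2km}(\overline Y)\to H^{2km}(Y_s)\bigr).
\end{equation}
In Betti cohomology this is $B^{\mathrm B}=\End_M(\bigwedge^kV)$, by the theorem of the fixed part. By comparison over $\C$, in de Rham cohomology it is $B(T)$, embedded in $\End(T_s)$ by evaluation at $s$. Since the crystalline Frobenius is functorial and multiplicative, $B_\p$ is stable under conjugation by $\varphi_s$.

Let $b\in B_\p$. By (F2), there is a unique linear endomorphism $b'$ of $\widehat T[1/p]$ with $b'\varphi=\varphi b$. By (F1), it is horizontal. Its value at $s$ is $\varphi_sb_s\varphi_s^{-1}$, which is also the value of some $b''\in B_\p$. The expansion map $\hA\to\Lambda[[t_1,\dots,t_d]]$ is injective, because it is injective modulo $p$. A formal horizontal section in characteristic zero is determined by its constant term. Hence $b'=b''$, which proves (F3). Properties (F1) and (F2) come from Theorem~\ref{thm.mazur}.

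The isomorphism of Theorem~\ref{thm.comparison} respects \eqref{eq.fixed}, and on endomorphisms it respects composition. Identifying \'etale and Betti cohomology, we obtain a Frobenius-equivariant isomorphism of algebras
\begin{equation}\label{eq.algebras}
B_\p\otimes_{E_\p}\Bcr\cong B^{\mathrm B}\otimes_\Q\Bcr .
\end{equation}
The primitive central idempotents of $B^{\mathrm B}\otimes\Qbar$ correspond to the highest weights in $\bigwedge^kV_{\Qbar}$. The Galois group permutes these through its action on the Dynkin diagram. Thus $K_M$ splits the center of $B^{\mathrm B}$. If $p$ splits completely in $K_M$, the center of $B^{\mathrm B}\otimes\Q_p$ is a product of copies of $\Q_p$. Since $\Bcr$ is a domain, every central idempotent on the right of \eqref{eq.algebras} then lies in $B^{\mathrm B}\otimes\Q_p$ and is fixed by Frobenius. So $\theta$ fixes every central idempotent of $B_\p$.
\end{proof}

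\subsection{Subfamilies with the same monodromy}

\begin{thm}\label{thm.subfamily}
Let $f\colon X\to S$ be a family, and let $f'$ be its pullback along a morphism $g\colon S'\to S$ of smooth, geometrically connected $E$-varieties. If $f$ and $f'$ have the same connected monodromy group in degree $n$, then $\NP_\p(f')=\NP_\p(f)$ for almost all $\p$.
\end{thm}
\begin{proof}
Choose the base point $s$ in the image of $g$. When $S$ is replaced by an \'etale neighborhood of $s$, replace $S'$ by a geometric component of its pullback which meets the fiber over the new base point. The monodromy of $S'$ is then Zariski dense in $M$.

Fix $k$ and let $T=\bigwedge^kH$. The $L_i$ in \eqref{eq.decomp} correspond to irreducible representations of $M_\C$, so the $g^*L_i$ are irreducible. By Proposition~\ref{prop.geometric}, we may apply Theorem~\ref{thm.slope} both to $g$ and to the identity of $S$. For almost all $\p$ this gives
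\[
\NP_\p(f')(k)=\lambda(U_\p)=\NP_\p(f)(k).
\]
There are only finitely many $k$ to consider.
\end{proof}

\subsection{Hodge-rigid families are generically ordinary}

\begin{thm}\label{thm.ordinary}
Let $f\colon X\to S$ be a family. The following hold for almost all $\p$ whose residue characteristic splits completely in $K_M$.
\begin{enumerate}
\item Each isotypic component $H_j$ of $H$ is stable under Frobenius. If $H_j$ is pure, its generic Newton polygon equals its Hodge polygon.
\item If $f$ is Hodge-rigid in degree $n$, then $f$ is generically ordinary at $\p$ in degree $n$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{prop.geometric} for $k=1$, the projector $\pi_j$ onto $H_j$ commutes with $\varphi$. So $H_j$ is stable.

Suppose that $H_j$ is pure, and let $T=\bigwedge^kH_j$ with $1\le k\le\operatorname{rk}H_j$. This is the image of the idempotent $\pi=\bigwedge^k\pi_j$ of $\bigwedge^kH$, which is horizontal, preserves the filtration, and commutes with $\varphi$. Hence (F1) and (F2) hold on $T$. We have $B(T)=\pi B(\bigwedge^kH)\pi$, so (F3) holds as well. The central idempotents of $B(T)$ are the products of $\pi$ with those of $B(\bigwedge^kH)$. By Proposition~\ref{prop.geometric} they are fixed by $\theta$. Thus the permutation $\tau$ for $T$ is the identity.

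Decompose $T$ as in \eqref{eq.decomp}. By Lemma~\ref{lm.pure}, each $U_i$ lies in a single degree $b_i$. By Proposition~\ref{prop.factor}, the map $p^{-b_i}u_i$ is a bijection of a lattice in $U_{i,\p}$ onto itself. So all slopes of $U_{i,\p}$ equal $b_i$. At the geometric generic point $x$ of the reduction of $S$, Theorem~\ref{thm.slope} now gives
\[
\lambda(T_x)=\min_ib_i .
\]
Since $\Fil^0L_i=L_i\ne\Fil^1L_i$, the right side is the smallest Hodge degree of $T$. Therefore the Newton and Hodge polygons of $H_j$ agree at $k$. Only finitely many pairs $(j,k)$ occur, so this proves (1). Statement (2) follows by summing over $j$.
\end{proof}

\begin{crl}\label{crl.conj}
Conjecture~\ref{conj.ord} holds for the generic fibers of every Hodge-rigid family.
\end{crl}
\begin{proof}
A set of primes of positive density splits completely in the compositum of the fields $K_M$ for $0\le n\le2m$. Apply Theorem~\ref{thm.ordinary} and Remark~\ref{rem.dense}.
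\end{proof}

\begin{rem}
Neither hypothesis in Theorem~\ref{thm.ordinary}(2) can be dropped. The family of Picard curves $y^3=x(x-1)(x-t_1)(x-t_2)$ is Hodge-rigid. For $p\equiv2\bmod 3$ it has no ordinary fiber, because Frobenius exchanges eigenspaces of $H^1(\mathscr O)$ of dimensions $1$ and $2$. The product of the Legendre family with the fixed curve $y^2=x^3-x$ has $K_M=\Q$ but is not Hodge-rigid. It has no ordinary fiber for $p\equiv3\bmod4$.
\end{rem}

\subsection{An example with hyperelliptic curves}
Let $q\in\Z[x]$ be any polynomial of degree $2g\ge2$ with distinct roots, and consider the one-parameter family
\[
y^2=q(x)(x-t).
\]
Its connected monodromy group is $Sp_{2g}$ \cite[\S10.1]{KaSa99}. So it is Hodge-rigid, and $K_M=\Q$. Write $(q(x)(x-t))^{(p-1)/2}=\sum_rc_r(t)x^r$. In terms of the Cartier--Manin matrix, Theorem~\ref{thm.ordinary} says that
\[
\det\bigl(c_{ip-j}(t)\bigr)_{1\le i,j\le g}\ne0\quad\text{in }\F_p[t]
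\]
for all but finitely many $p$. Letting $t$ tend to a root of $q$ would only give this at the ordinary primes of a fixed curve of genus $g-1$.

\section{Applications to the ordinarity conjecture}

\subsection{Abelian varieties}
Let $Sh$ be a geometric connected component of a Shimura variety of Hodge type at neat level, with its universal abelian scheme. Let $G$ be its generic Mumford--Tate group. At almost all primes, the $\mu$-ordinary locus is open and dense in the reduction of $Sh$ \cite{Wor13,KMS22}. When $p$ splits completely in the reflex field, the $\mu$-ordinary Newton polygon is the ordinary one.

\begin{thm}\label{thm.shimura}
Let $Z\subset Sh$ be a smooth, geometrically connected, locally closed subvariety defined over a number field. Suppose that one of the following holds.
\begin{enumerate}
\item The connected monodromy group of $Z$ is $G^{\mathrm{der}}$.
\item The group $G^{\mathrm{ad}}$ is $\Q$-simple, and $Z$ is Hodge generic of positive dimension.
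\end{enumerate}
Then for almost all $\p$ the generic point of the reduction of $Z$ has the $\mu$-ordinary Newton polygon.
\end{thm}
\begin{proof}
The connected monodromy group of a family is a normal subgroup of the derived group of its generic Mumford--Tate group \cite[Thm.~1]{And92}. In case (1), the groups of $Z$ and $Sh$ are therefore equal, and Theorem~\ref{thm.subfamily} applies.

In case (2), the group of $Z$ is a connected normal $\Q$-subgroup of $G^{\mathrm{der}}$. If it were trivial, the theorem of the fixed part would make the period map constant on $Z$. So it equals $G^{\mathrm{der}}$, and we are in case (1).
\end{proof}

\begin{crl}\label{crl.abelian}
Let $Y$ be a complex abelian variety whose adjoint Mumford--Tate group is $\Q$-simple. If $Y$ cannot be defined over $\Qbar$, then Conjecture~\ref{conj.ord} holds for $Y$.
\end{crl}
\begin{proof}
Realize $Y$ as the fiber over a point $y$ of a Shimura variety attached to its Mumford--Tate group. Let $Z$ be the smooth locus of the smallest closed $\Qbar$-subvariety containing $y$. Then $Z$ is Hodge generic and has positive dimension, and $Y$ is a generic fiber of the family over $Z$. By Theorem~\ref{thm.shimura}, this family is generically ordinary at almost all primes that split completely in the reflex field. Remark~\ref{rem.dense} finishes the proof.
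\end{proof}

\begin{rem}
By the computations of Mumford--Tate groups in \cite{Rib83}, the corollary covers every simple abelian variety of prime dimension which is not defined over $\Qbar$. It likewise covers those of odd dimension with endomorphism ring $\Z$.
\end{rem}

\subsection{Lefschetz pencils}

\begin{crl}
Let $Z$ be a smooth, projective, geometrically connected variety of even dimension $n+1$ over a number field, and fix a Lefschetz pencil of hyperplane sections. For almost all $\p$, the Newton and Hodge polygons of the vanishing cohomology of the generic member modulo $\p$ agree. In particular, the generic member is ordinary at almost every prime at which $Z$ is ordinary.
\end{crl}
\begin{proof}
The space $V$ is the direct sum of the constant part $H^n(Z)$ and the vanishing cohomology. The group $M$ is the full symplectic group of the latter \cite[4.4.1]{Del80}. So $K_M=\Q$, and the vanishing cohomology, if nonzero, is a pure isotypic component. Theorem~\ref{thm.ordinary}(1) gives the first statement. The rest of the cohomology of a member comes from $Z$, by the weak Lefschetz theorem and Poincar\'e duality.
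\end{proof}

\subsection{Calabi--Yau threefolds}
By a Calabi--Yau threefold we mean a smooth projective threefold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. Its deformations are unobstructed and projective. It is therefore a fiber of a family with surjective Kodaira--Spencer map. The next result makes no assumption on how that family degenerates.

\begin{thm}
Let $f$ be a family of Calabi--Yau threefolds with $h^{2,1}\ge2$ whose Kodaira--Spencer map is surjective at some point. Then $f$ is Hodge-rigid. Consequently, Conjecture~\ref{conj.ord} holds for its generic fibers.
\end{thm}
\begin{proof}
Outside degree $3$, each cohomology group has a single Hodge type. So we may take $n=3$. Write $H_\C$ as a direct sum of irreducible complex subvariations. One of them, say $H'$, contains the line $\Fil^3$. Since the Kodaira--Spencer map is generically surjective, the sections of $\Fil^3$ and their first derivatives generically span $\Fil^2$. Hence $H'\supset\Fil^2$, and the complex conjugate variation $H''$ contains $\overline{\Fil^2}$. It follows that $H_\C=H'+H''$.

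If $H'=H''$, then $H_\C$ is irreducible. Otherwise the sum is direct, so $H'=\Fil^2$ and $H''=\overline{\Fil^2}$. Read from the top, their Hodge numbers are $(1,h^{2,1})$ and $(h^{2,1},1)$. These sequences differ because $h^{2,1}\ge2$. The variation on an irreducible local system is unique up to shift, so $H'$ and $H''$ are not isomorphic as local systems.

In both cases all multiplicity spaces are lines, and $f$ is Hodge-rigid. The last statement is Corollary~\ref{crl.conj}.
\end{proof}

\begin{thebibliography}{BeOg78}

\bibitem[And92]{And92} Y.~Andr\'e. Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part. {\em Compositio Math.}, 82:1--24, 1992.

\bibitem[BO78]{BeOg78} P.~Berthelot and A.~Ogus. {\em Notes on crystalline cohomology}. Princeton University Press, 1978.

\bibitem[Bla26]{Bla26} R.~Blache. Generic ordinarity for abelian coverings of the projective line. 2026, arXiv:2607.21033.

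\bibitem[BZ09]{BoZa09} F.~Bogomolov and Yu.~Zarhin. Ordinary reduction of K3 surfaces. {\em Cent. Eur. J. Math.}, 7:206--213, 2009.

\bibitem[Bou01]{Bou01} I.~Bouw. The $p$-rank of ramified covers of curves. {\em Compositio Math.}, 126:295--322, 2001.

\bibitem[Del71]{Del71} P.~Deligne. Th\'eorie de Hodge II. {\em Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem[Del80]{Del80} P.~Deligne. La conjecture de Weil II. {\em Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[Del87]{Del87} P.~Deligne. Un th\'eor\`eme de finitude pour la monodromie. In {\em Discrete groups in geometry and analysis}, Progr. Math. 67, pages 1--19. Birkh\"auser, 1987.

\bibitem[Fal89]{Fal89} G.~Faltings. Crystalline cohomology and $p$-adic Galois-representations. In {\em Algebraic analysis, geometry, and number theory}, pages 25--80. Johns Hopkins University Press, 1989.

\bibitem[FM87]{FoMe87} J.-M.~Fontaine and W.~Messing. $p$-adic periods and $p$-adic \'etale cohomology. In {\em Current trends in arithmetical algebraic geometry}, Contemp. Math. 67, pages 179--207. Amer. Math. Soc., 1987.

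\bibitem[Igu58]{Igu58} J.~Igusa. Class number of a definite quaternion with prime discriminant. {\em Proc. Nat. Acad. Sci. U.S.A.}, 44:312--314, 1958.

\bibitem[Kat72]{Kat72} N.~Katz. Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration). {\em Invent. Math.}, 18:1--118, 1972.

\bibitem[Kat79]{Kat79} N.~Katz. Slope filtration of $F$-crystals. {\em Ast\'erisque}, 63:113--163, 1979.

\bibitem[KS99]{KaSa99} N.~Katz and P.~Sarnak. {\em Random matrices, Frobenius eigenvalues, and monodromy}. Amer. Math. Soc., 1999.

\bibitem[KMS22]{KMS22} M.~Kisin, K.~Madapusi Pera, and S.~W.~Shin. Honda--Tate theory for Shimura varieties. {\em Duke Math. J.}, 171:1559--1614, 2022.

\bibitem[Kob75]{Kob75} N.~Koblitz. $p$-adic variation of the zeta-function over families of varieties defined over finite fields. {\em Compositio Math.}, 31:119--218, 1975.

\bibitem[KS20]{KrSh20} R.~Krishnamoorthy and M.~Sheng. Periodic de Rham bundles over curves. Preprint, 2020.

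\bibitem[LMS23]{LMS23} Y.~Lin, E.~Mantovan, and D.~Singhal. Abelian covers of $\mathbb P^1$ of $p$-ordinary Ekedahl--Oort type. 2023, arXiv:2303.13350.

\bibitem[Man61]{Man61} Yu.~Manin. The Hasse--Witt matrix of an algebraic curve. {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 25:153--172, 1961.

\bibitem[Maz73]{Maz73} B.~Mazur. Frobenius and the Hodge filtration (estimates). {\em Ann. of Math.}, 98:58--95, 1973.

\bibitem[MS11]{MuSr11} M.~Musta\c{t}\u{a} and V.~Srinivas. Ordinary varieties and the comparison between multiplier ideals and test ideals. {\em Nagoya Math. J.}, 204:125--157, 2011.

\bibitem[Noo95]{Noo95} R.~Noot. Abelian varieties---Galois representation and properties of ordinary reduction. {\em Compositio Math.}, 97:161--171, 1995.

\bibitem[Ogu82]{Ogu82} A.~Ogus. Hodge cycles and crystalline cohomology. In {\em Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900, pages 357--414. Springer, 1982.

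\bibitem[Pin98]{Pin98} R.~Pink. $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture. {\em J. Reine Angew. Math.}, 495:187--237, 1998.

\bibitem[Rib83]{Rib83} K.~Ribet. Hodge classes on certain types of abelian varieties. {\em Amer. J. Math.}, 105:523--538, 1983.

\bibitem[Wed99]{Wed99} T.~Wedhorn. Ordinariness in good reductions of Shimura varieties of PEL-type. {\em Ann. Sci. \'Ecole Norm. Sup.}, 32:575--618, 1999.

\bibitem[Wor13]{Wor13} D.~Wortmann. The $\mu$-ordinary locus for Shimura varieties of Hodge type. 2013, arXiv:1310.6444.

\end{thebibliography}
\end{document}
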